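# A Polynomial-Time Approximation Scheme for Maximum Weight Independent Set of Pseudo-Disks

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic PTAS for maximum weight independent set of pseudo-disks in the plane. For every fixed $\varepsilon>0$, it finds a $(1-\varepsilon)$-approximation in $n^{O(1/\varepsilon)}$ time. Previously, only a constant factor was known in polynomial time, and $1-\varepsilon$ only in quasi-polynomial time. The scheme extends to the discrete version of the problem. Its main idea is to describe most of a separator with $O(\log\log n)$ bits per object, rather than $\log n$.

## 1 Introduction

Consider a family $F$ of $n$ objects in the plane, where each object $v$ has a weight $w(v)>0$. A subfamily is *independent* when its members are pairwise disjoint. We seek one of largest total weight, and denote that weight by $\mathrm{opt}$. Our objects are *pseudo-disks*: closed Jordan regions whose boundaries pairwise cross at most twice.

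For fat objects, shifted quadtrees give a PTAS [Cha03, EJS05], but pseudo-disks have no notion of size on which to base a quadtree. Chan and Har-Peled [CH12] showed that local search is a PTAS for unweighted pseudo-disks. In the weighted case they obtained a constant factor by LP rounding. Adamaszek, Har-Peled and Wiese [AHW19] later gave a quasi-polynomial scheme for arbitrary polygons, which has since been extended to much larger graph classes [PLW20, BC26]. To our knowledge, a PTAS for weighted pseudo-disks has remained open. Munaro [Mun26] notes that it would follow from an efficient version of an open structural conjecture (see also [GMY24]).

We obtain such a PTAS, with running time $n^{O(1/\varepsilon)}$ (Theorem 5.2). The same holds for the discrete problem, in which objects conflict only at given points (Theorem 5.3). There too, constant factors were known [CH12, BRR26].

The quasi-polynomial schemes recurse to depth about $\log n$, so they can afford to lose only an $\varepsilon/\log n$ fraction per level. Each separator is then defined by polylogarithmically many objects of the optimum, all of which must be guessed. We avoid this in two ways, according to the weight of an object relative to the current subproblem.

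**Light objects via LP.** For the light objects, we compute a list of polylogarithmically many separators, one of which is cheap for any given solution. Trying all of them at every level yields only polynomially many subproblems.

**Heavy objects via sketches.** For the heavy objects, we decompose the plane into polylogarithmically many cells and guess only which cells an object meets. A parity argument shows that such a coarse guess separates the other objects just as the object itself would. Exact positions are needed only in a final problem of treewidth $O(1/\varepsilon)$.

**Discussion.** Several ingredients come from earlier work.

- Separators built from cuttings appear in [AHW19, MRR15], and separators made of paths to sampled objects in [MP22, PLW20].
- Chuzhoy and Ene [CE16] used coarse descriptions of regions to speed up the scheme for rectangles.
- Bonnet and Chang [BC26] also combine separators for fractional solutions with the ellipsoid method.
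- Crossing parity is a standard tool for pseudo-disks [BPR13], and the layering in Section 4.4 is Baker's [Bak94].

The new parts are the sketches and the recursion built on them.

## 2 Preliminaries

Fix $\varepsilon<1/2$, and put $k=\lceil 1/\varepsilon\rceil$ and $L=\lceil\log n\rceil$. We assume that $n$ exceeds a threshold depending on $\varepsilon$; smaller instances are solved by brute force. Constants in $O(\cdot)$ are absolute, and $o(\cdot)$ refers to $n\to\infty$ with $\varepsilon$ fixed. The input is the arrangement of the boundaries, in general position.

Snoeyink and Hershberger [SH89] proved that an arrangement of closed and bi-infinite curves that pairwise cross at most twice can be swept, starting from any of its curves, by local moves preserving this property. We sweep with a line that starts to the left of all objects. This takes $O(n^2)$ moves, each found by inspection. It redraws every object as a polygon bounded by two $x$-monotone chains. The *events* (crossings, and leftmost and rightmost points of objects) get distinct $x$-coordinates.

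We use three known facts.

**(F1)** If $v_1,\dots,v_t$ are pairwise disjoint objects, then $u\setminus\bigcup v_i$ is connected or empty for every object $u$. Indeed, each $v_i$ misses $u$, contains it, lies inside it, or cuts a single cap off it.

**(F2)** Given pairwise disjoint connected sets, join two of them whenever some object meets these two and no other. The resulting graph is planar [Kes20]. Hence no five of the sets are shattered. By Sauer's lemma, among $t$ such sets there are $O(t^4)$ possibilities for those met by an object.

**(F3)** For $Z\subseteq F$, let $\varphi(Z)$ be the maximum of $\sum_{v\in Z}w(v)x_v$ over all *feasible* $x$, meaning that $x\ge0$ and $\sum_{v\ni p}x_v\le1$ for every point $p$. By [CH12], $\varphi(F)=O(\mathrm{opt})$, and every feasible $x$ satisfies $\sum x_ux_v=O(\sum_v x_v)$, where the first sum is over pairs with crossing boundaries. By duality, there is a finitely supported measure $z$ of total mass $\varphi(Z)$ with $z(v)\ge w(v)$ for all $v\in Z$. Thus the objects of $Z$ inside a set $\Omega$ have $\varphi$-value at most $z(\Omega)$.

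**Decompositions.** Enclose everything in a large box. For $R\subseteq F$, let $\mathrm{VD}(R)$ be the vertical decomposition of the arrangement of $R$. Let $\mathrm{SD}(R)$ be its refinement into slabs by full vertical lines through the events of $R$. The *cells* are the vertices, open edges and open trapezoids, together with the outside of the box.

An object *cuts* a cell if it meets the cell without containing it. Members of $R$ cut no cell. By general position, an object that meets only the boundary of a cell contains one of at most six points determined by the cell: its corners, and one event on each vertical side.

Let $G$ be the graph on the cells of $\mathrm{SD}(F)$ in which two cells are adjacent if one lies on the boundary of the other. This is a triangulation of the sphere. We identify unions of cells with vertex sets of $G$, which preserves connectivity. Disjoint objects are not adjacent. Planarity gives two more facts.

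**(F4)** A minimal set separating two vertices of a triangulation is a cycle, with the two vertices on opposite sides.

**(F5)** In a family of pairwise disjoint connected sets, $t$ of which are objects, at most $\max(2t-4,0)$ of the others are adjacent to three or more of these objects.

**Lemma 2.1.** *Let $\nu$ be a distribution on $F$ and let $0<\eta\le1$. Let $\delta$ be the probability that two independent samples from $\nu$ have crossing boundaries. In polynomial time one can find a set $R$ of at most $r=O(L/\eta)$ objects such that $\mathrm{VD}(R)$ has $O(r+\delta r^2)$ cells, each cut by objects of total probability at most $\eta$.*

*Proof:* Draw $r$ samples. Over all $R$, only $n^{O(1)}$ sets can occur as cells. Among those cut with probability more than $\eta$, the expected number that no sample cuts is below $1/2$. The expected number of crossings is $O(\delta r^2)$. Apply Markov's inequality and the method of conditional expectations. ∎

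**Lemma 2.2.** *Let a planar graph have total vertex weight $W$ and a spanning forest with at most $r$ roots, and let $1\le s\le r$. One can delete $O(\sqrt{rs}\log 2s)$ vertex-to-root paths so that every remaining component weighs at most $W/s$.*

*Proof:* Triangulate the graph. Let $Q$ be its dual, without the edges dual to forest edges. By Euler's formula, $Q$ has cycle rank less than $r$. A planar graph of cycle rank $\rho$ has no grid minor of side greater than $\sqrt\rho+1$, so it has treewidth $O(\sqrt{\rho+1})$ [RST94].

Move the weight of each vertex to an incident triangle. Repeatedly halve every component of $Q$ heavier than $W/s$. There are $O(\log 2s)$ rounds. Each involves at most $s$ components of total cycle rank at most $r$, and so removes $O(\sqrt{rs})$ triangles. Delete the paths from the corners of the removed triangles to their roots.

If a vertex $u$ remains, no vertex of its subtree is a corner of a removed triangle. Walking around this subtree crosses at most one forest edge, so all triangles incident to $u$ lie in one remaining component of $Q$. Adjacent vertices share a triangle, and the lemma follows. ∎

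## 3 Separating the Light Objects

### 3.1 Windows and bands

Discard the objects lighter than $\varepsilon\max_v w(v)/n$, and scale the weights into $[1,n/\varepsilon]$. Put
$$g=L^{12},\qquad h=\lfloor L^{1/(4k)}\rfloor,\qquad \kappa=h^k\le L^{1/4}.$$
Discard the objects for which $\lfloor\log_g w(v)\rfloor$ has a given residue modulo $k$, and do the same for the base $h$. We try all $k^2$ pairs of residues; for the best pair, the total loss is at most $3\varepsilon\,\mathrm{opt}$.

The remaining weights lie in *windows* $[\lambda,\lambda g^{k-1})$, where consecutive values of $\lambda$ differ by a factor $g^k$. They also lie in *bands* $[\mu,\mu h^{k-1})$, where consecutive values of $\mu$ differ by a factor $\kappa$. An object below window $\lambda$ weighs less than $\lambda/g$, and an object below band $\mu$ weighs less than $\mu/h$. A factor $g^k$ spans $O(k)$ bands.

### 3.2 Fences

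A *node* is a set $Z\subseteq F$ together with a window $\lambda$ such that $\varphi(Z)\le\lambda g^k/\sqrt g$. Its objects of weight at least $\lambda$ are *heavy*, and the others are *light*. Let $z$ be the measure of (F3) for $Z$.

A *fence* is a closed union $Y$ of cells of some $\mathrm{VD}(R)$, with $|R|=L^{O(k)}$, such that every component $\Omega$ of its complement has $z(\Omega)\le\lambda/\sqrt g$. These components are the *rooms*. The light objects inside a room $\Omega$ form a node $Z_\Omega$ for the next lower window.

**Lemma 3.1.** *In polynomial time one can compute a list of $O(L^5)$ fences with the following property. For every independent $S\subseteq Z$, some fence in the list meets light objects of $S$ of total weight only $O(\varphi(Z)/L^2)$.*

*Proof:* Write $\varphi=\varphi(Z)$ and $\theta=\lambda/g$. If $\varphi\le\lambda/\sqrt g$, take the empty fence. Otherwise, first fix a feasible $x$ supported on the light objects. Give $v$ the cost $c_v=x_vw(v)$, and let $M=\sum c_v\le\varphi$.

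If $M\le\theta$, take $R=\emptyset$. If not, apply Lemma 2.1 with $\nu=c/M$ and $\eta=\theta/M$. Since $c/\theta$ is feasible, (F3) gives $\delta=O(\theta/M)$. In both cases $\mathrm{VD}(R)$ has $N=O(L^2\varphi/\theta)$ cells. The objects containing any one point cost at most $\theta$, so those meeting the closure of a cell cost at most $8\theta$.

By the Lipton–Tarjan theorem [LT80], deleting $O(\sqrt{Ns})$ vertices of an $N$-vertex planar graph leaves components with at most a $1/s$ fraction of any given measure. Apply this to the cells, with measure $z$ and $s=\varphi\sqrt g/\lambda$. The closure of the deleted cells is a fence, and the objects meeting it cost
$$O(\theta\sqrt{Ns})=O(L\varphi g^{-1/4})\le c_0\varphi/L^2$$
for an absolute constant $c_0$.

Now consider the linear system asking for a feasible $x$ under which every fence costs at least $2c_0\varphi/L^2$. We have just given an oracle that finds a violated constraint for every $x$. The ellipsoid method therefore finds polynomially many fences that already make the system infeasible. By LP duality, we get a distribution on these fences whose expected cost is at most $2c_0\varphi/L^2$ for every feasible $x$.

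Sample $O(L^5)$ fences from this distribution so that each object is met with a frequency within $L^{-2}$ of its probability. Hoeffding's bound and conditional expectations do this deterministically. For any $S$, the average loss over the sample is $O(\varphi/L^2)$. ∎

Start from the node $F$, with the lowest admissible window. Give each node the nonempty children $Z_\Omega$, for all rooms of all fences in its list. This tree has depth $O(L/\log L)$. Each object lies in $(O(L^5))^{O(L/\log L)}=n^{O(1)}$ nodes, so the tree has polynomial size.

Call an independent set $S\subseteq Z$ *consistent* with the node if some listed fence misses all light objects of $S$, and $S\cap Z_\Omega$ is consistent with each child $Z_\Omega$ of that fence. Subsets of consistent sets are consistent.

Given an optimal solution, choose its best fences from the root down. Objects in different chosen nodes of equal depth are disjoint, so the $\varphi$-values of these nodes sum to at most $\varphi(F)=O(\mathrm{opt})$. Hence we have the following.

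**Corollary 3.2.** *Some independent set of weight $(1-3\varepsilon-o(1))\,\mathrm{opt}$ is consistent with the root.*

## 4 Sketching the Heavy Objects

Throughout this section, fix a node $(Z,\lambda)$, a fence $Y$, and a set $A\subseteq F$ of at most two disjoint objects.

### 4.1 A coarse decomposition

**Lemma 4.1.** *In polynomial time one can compute a decomposition $\mathrm{SD}(R)$ with $m=L^{O(k)}$ cells, in which $Y$ and the members of $A$ are unions of cells, such that:*

*(i) the cells cut by any heavy object have total $z$-measure at most $\lambda/\sqrt g$;*

*(ii) the closure of any cell meets at most 14 pairwise disjoint heavy objects.*

*Proof:* Start with $A$ and the objects defining $Y$. Adding objects to $R$ never destroys either property.

For (i), apply Lemma 2.1 to the uniform distribution on the violating objects, with $\eta=1/(2g^k\sqrt g)$. The expected measure of the cut cells is at most $\lambda/(2\sqrt g)$. Adding the sample thus repairs at least half of the violators, and $O(L)$ rounds suffice.

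For (ii), it suffices to ensure that no cell meets nine pairwise disjoint heavy objects. Every heavy object carries at least a $g^{-k}$ fraction of $z$. So the greedy algorithm finds a set $P$ of $O(Lg^k)$ points piercing them all. Assign to each heavy object one point of $P$ that it contains.

Call a 9-tuple of disjoint heavy objects *bad* if they all meet one cell. Apply Lemma 2.1 to a random member of a random bad tuple, with $\eta=1/(200|P|^9)$, obtaining a sample $R'$. We claim that fewer than half of the bad tuples have a common cell in $\mathrm{VD}(R')$. Then $O(L)$ rounds suffice again.

Suppose not. Then there is a set $\mathcal T$, containing at least a $1/(2|P|^9)$ fraction of the bad tuples, whose tuples all have such a cell and the same assigned points $p_1,\dots,p_9$. Any fixed cell is cut by a member of at most a $0.09$ fraction of the tuples in $\mathcal T$. A random choice therefore gives $t_1,t_2,t_3\in\mathcal T$, with common cells $\tau_1,\tau_2,\tau_3$, such that no member of $t_i$ cuts $\tau_j$ for $i\ne j$. The three cells are distinct, since the members of $t_i$ do cut $\tau_i$.

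For $i\neq j$, at most one member of $t_i$ contains $\tau_j$. This excludes at most six of the nine positions. In each of three remaining positions $l$, the member of $t_i$ meets $p_l$ and $\tau_i$, and none of the other points or cells. This gives $K_{3,3}$, contradicting (F2). ∎

From now on, cells are those of Lemma 4.1. By (i), *every heavy object contains a cell.*

### 4.2 Sketches

The *zone* $[v]$ of a heavy object $v$ is the union of the cells it meets. By (F2) there are $O(m^4)$ zones. A zone meets every vertical line in an interval, so from any point outside it, some vertical ray misses it.

Heavy objects with the same zone are *twins*. An object *clears* a zone if it is disjoint from some heavy object with that zone. We write $\alpha\cdot\beta$ for the parity of the number of crossings of two curves, after a generic perturbation.

**Lemma 4.2.** *Let $a,b$ be intersecting objects, let $p\in a$ and $p'\in b$, and let $\gamma$ be a closed curve. Suppose $\gamma$ consists of arcs missing $a\cup b$ and of* chords. *Here a chord is an arc inside a heavy object $v$ such that $a$ clears $[v]$, the points $p,p'$ are outside $[v]$, and the cells containing the two ends of the arc miss $a\cup b$. Then $\gamma$ has the same winding parity around $p$ and $p'$.*

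*Proof:* Pick $q\in a\cap b$. Let $P$ go from $p$ to $q$ in $a$, and then to $p'$ in $b$. It suffices to show that $\beta\cdot P=0$ for every chord $\beta\subset v$.

Let $v'$ be a twin of $v$ disjoint from $a$. Reroute $\beta$ to an arc $\beta'$ with the same ends, running through its two end cells and $v'$. The closed curve $\beta+\beta'$ lies in $[v]$, so it winds around neither $p$ nor $p'$. Hence $\beta\cdot P=\beta'\cdot P$.

The object $b$ is simply connected and contains neither end of $\beta'$. So this parity is unchanged if we replace the second half of $P$ by a path in $b\setminus v'$, which exists by (F1). Both halves of $P$ then miss $\beta'$. ∎

A *sketch* consists of a closed union $X$ of cells and a set of zones. A cell is *free* if it lies neither in $X$ nor in these zones. An object *survives* if it misses $X$, meets a free cell, and clears every zone of the sketch.

Given a set $U$ of objects, form the intersection graph of the free cells and the survivors in $U$. The union of a connected component is an *island* of $U$. There are at most $m$ islands, and they are disjoint and connected. All of this can be computed from the sketch.

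Now suppose the zones are those of a set $D$ of pairwise disjoint heavy objects. We then write the sketch as $(X,D)$. Its *faces* are the components of the complement of $X\cup\bigcup D$. For a survivor $a$, the set $a\setminus\bigcup D$ lies in a single face by (F1). We call this face the *home* of $a$. A survivor may intersect members of $D$, but then its home is adjacent to them.

**Lemma 4.3.** *(i) Intersecting survivors have the same home. Thus every island has a home, which is adjacent to all members of $D$ that the island meets.*

*(ii) The survivors meeting any one cell have $O(1)$ different homes.*

*Proof:* Let $a,b$ be survivors, and take points $p\in a$ and $p'\in b$ in free cells. If the homes differ, (F4) gives a cycle $\gamma\subseteq X\cup\bigcup D$ separating $p$ from $p'$. It does not lie within a single object. So it consists of arcs in $X$ and of arcs $\beta\subset v\in D$ with both ends in $X$. If $a$ and $b$ intersect, this contradicts Lemma 4.2, which proves (i).

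For (ii), it is enough to consider a trapezoid $\tau$, since an object meeting any other cell meets one of the $O(1)$ trapezoids around it. For each survivor $a$ meeting $\tau$, fix a generic point $q_a\in a\cap\tau$. For each of the at most 14 objects $v\in D$ meeting $\tau$, we make a record as follows.

Fix a twin $v_a$ of $v$ disjoint from $a$, and a vertical ray $\rho_a$ from $q_a$ that misses $v_a$. Consider the cells of $[v]$ in the slab of $\tau$ that lie beyond $\tau$ in the direction of $\rho_a$. Take a path in $v_a$, within the slab, from $\tau$ to the farthest of them. After it last leaves $\tau$, this path meets all these cells and stays on one side of $\rho_a$. Record the direction of the ray, and that side.

We claim that survivors $a,b$ with equal records have the same home. Let $P=P_a+P_\tau+P_b$ go from $p$ to $q_a$ in $a$, then $x$-monotonically to $q_b$ in $\tau$, and then to $p'$ in $b$. This path misses $X$, so it suffices to show $\beta\cdot P=0$ for each arc $\beta\subset v$ of $\gamma$ as above.

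Let $\beta_a$ and $\beta_b$ be the reroutings of $\beta$ that miss $a$ and $b$, as in Lemma 4.2. Then $\beta\cdot P_a$ is the winding parity of $\beta+\beta_a$ around $q_a$, and similarly for $b$. If $v$ misses $\tau$, both parities vanish, and so does $\beta\cdot P_\tau$. Otherwise,
$$\beta\cdot P=\beta\cdot(\rho_a+P_\tau+\rho_b)+\beta_a\cdot\rho_a+\beta_b\cdot\rho_b.$$
The first term counts the ends of $\beta$ lying between the two rays.

The arc $\beta_a$ can cross $\rho_a$ only while travelling from an end of $\beta$ to $v_a$, inside a cell of the slab beyond $\tau$. Let it reach $v_a$ on the recorded side. Such an end then contributes to $\beta_a\cdot\rho_a$ exactly when it lies on the other side of $\rho_a$. The same holds for $b$. So the last two terms together also count the ends between the rays, and the total is even. ∎

### 4.3 Separators with short descriptions

Call the components of $Y$ *walls*. For each wall and each room, fix a spanning tree of the adjacency graph of its cells. A *feature* is a wall, or the closure of the union of the cells on a path in one of these trees. There are at most $2m^2$ features, and each meets at most one room.

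**Lemma 4.4.** *Let $S$ be a set of pairwise disjoint heavy objects, each of weight at most $\theta$, with total weight $W\le\kappa\sqrt h\,\theta$. One can choose $t=o(W/\theta)$ features and members of $S$ such that:*

*(i) the members of $S$ meeting their union weigh $O(t\theta)$;*

*(ii) each component of the complement of their union contains members of $S$ of total weight at most $\theta\sqrt h$.*

*Proof:* We may assume $s=W/(\theta\sqrt h)>1$. Put the weight of each member of $S$ on one of its vertices in $G$. Call a feature *crowded* if the members of $S$ meeting it weigh more than $\theta$. Sampling by weight gives a set $S'\subseteq S$ of size $O((W/\theta)\log m)$ that meets every crowded feature.

Call a wall *quiet* if it misses $S'$. Call the components of $G$ minus the quiet walls *blocks*. Blocks and quiet walls form a tree under adjacency. Indeed, by (F4), any two blocks are separated by a single quiet wall, which rules out cycles.

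Select at most $s$ nodes of this tree whose removal leaves components of weight at most $W/s$. Remove the selected walls. Also remove each quiet wall that is adjacent to a selected block and lies on the tree path from it to another selected block. This removes $O(s)$ uncrowded features. If no block is selected, we are done.

Otherwise, let $K$ be the union of the selected blocks. Contract each component of $G-K$ to one vertex, keeping its weight. Such a component has at most one unremoved wall adjacent to $K$. Removing that wall separates the component from $K$ and leaves pieces of weight at most $W/s$. So the deletion of a contracted vertex can be simulated by one uncrowded feature.

Contract each member of $S'$ lying in $K$ to a root. A selected block containing no such member is a single room; make one of its vertices a root. Call a cell of $K$ *marked* if its closure meets a root. Direct each cell of $K$ that meets no root to an adjacent cell, as follows.

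- A marked cell is directed to a boundary cell that meets a root.
- In a wall or room containing marked cells, an unmarked cell is directed along the fixed tree toward a nearest marked cell.
- In any other room, the cells are directed along the fixed tree to a cell adjacent to a wall in the same block. That cell is directed into the wall.

Cells are connected in $G$, so these directions lift to a spanning forest of the contracted graph. Inside a cell that meets a root, we direct vertices toward a root, and each contracted component of $G-K$ is directed to any neighbor. A path to a root is now covered by at most one such component, two uncrowded features, one closed cell, and one member of $S'$. By Lemma 4.1(ii), the members of $S$ meeting the corresponding features and object weigh $O(\theta)$.

There are $r=O((W/\theta)\log m)$ roots. Lemma 2.2 finishes the proof, with
$$t=O(\sqrt{rs}\log 2s)=O\big((W/\theta)\,h^{-1/4}\sqrt{\log m}\,\log L\big)=o(W/\theta).\qquad∎$$

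### 4.4 Reducing the treewidth

Let $T$ be a set of pairwise disjoint heavy objects. Let $E$ be a graph on $T$ whose edges are drawn as disjoint polygonal arcs that meet $\bigcup T$ only at their ends. Assume that every cell meets $O(1)$ arcs.

A *substitute* for $v\in T$ is a twin of $v$ that clears the zones of all other members of $T$ and misses all arcs not ending at $v$. Let $J$ be the graph on $T$ in which $u$ and $v$ are adjacent if $uv\in E$, or if some substitutes for $u$ and $v$ intersect.

**Lemma 4.5.** *For any nonnegative weights on $T$, one can delete at most an $\varepsilon$ fraction of the weight so that the rest of $J$ has treewidth $O(k)$.*

*Proof:* Refine $G$ so that the arcs are unions of its cells. Let $H$ be the planar adjacency graph of the following sets: the members of $T$, the open arcs, and the *pieces*. A piece is a component of a cell minus the members of $T$ and the arcs. Each vertex of $H$ *charges* $O(1)$ members of $T$:

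- an object charges itself;
- a piece charges the objects meeting the closure of its cell;
- an arc charges the objects meeting the two cells that contain its ends.

Let $N\subseteq V(H)$, and let $u,v$ be adjacent in $J$ and not charged by $N$. We claim that they lie in the same component of $H-N$. This is clear if $uv\in E$. Otherwise, let $a,b$ be intersecting substitutes for $u,v$. Choose $p\in a$ in a cell contained in $u$, and $p'\in b$ in a cell contained in $v$. These points lie in no zone of another member of $T$.

If the claim fails, (F4) gives a cycle $\gamma\subseteq\bigcup N$ separating $p$ from $p'$. Its parts in pieces and arcs miss $a\cup b$. Its parts in objects end on the closure of a piece of $N$, or at the end of an arc of $N$. By the charging rules, the cells containing these ends miss $u$ and $v$, and hence also $a$ and $b$. This contradicts Lemma 4.2.

Next, the vertices of $H$ meeting a cell $\tau$ induce a connected graph. It consists of $O(1)$ objects and arcs together with mutually nonadjacent pieces, so its diameter is $O(1)$. Hence every vertex charging $v$ is within distance $O(1)$ of $v$ in $H$.

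Take a breadth-first layering of $H$. Let $N_0$ consist of every $\ell$th layer, where $\ell=O(k)$ is large enough. For some shift, the objects charged by $N_0$ carry at most an $\varepsilon$ fraction of the weight. Delete them.

The graph $H-N_0$ has treewidth $O(k)$ [Bak94]. Thus every set of remaining objects has a balanced separator $N_1$ of size $O(k)$ in $H-N_0$. By the claim, applied to $N_0\cup N_1$, the $O(k)$ objects charged by $N_1$ form a balanced separator for that set in the rest of $J$. This implies treewidth $O(k)$ [RS86]. ∎

## 5 Approximation by Dynamic Programming

### 5.1 The algorithm

A *subproblem* consists of a node $(Z,\lambda)$, a set $A$ of at most two disjoint objects, and a connected component $C$ of the intersection graph of those objects of $Z$ that miss $\bigcup A$. There are polynomially many subproblems.

Working from the leaves up, we compute an independent set $\mathrm{sol}(C)\subseteq C$ for each subproblem. Let $\mathrm{sol}(Z,A)$ be the union of these sets over all components $C$. The output is $\mathrm{sol}(F,\emptyset)$.

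To compute $\mathrm{sol}(C)$, we try every listed fence $Y$, build the cells of Lemma 4.1, and keep the best result. We use two procedures.

**Exit**$(U)$ takes a set $U$ whose light objects miss $Y$. Each component $K$ of the intersection graph of these light objects lies in a room $\Omega$. For each $K$, take the heaviest of the sets $K\cap\mathrm{sol}(Z_\Omega,A')$ over all $A'$. Return their union.

**Solve** takes a set $U$ of objects, a sketch, a band $\mu$, and a set $B$ of at most two objects. It returns an independent subset of $U_B$, the set of objects of $U$ that miss $\bigcup B$. One candidate is $\mathrm{Exit}(U_B)$. If $\mu\kappa>\lambda$, further candidates come from all guesses of the following data.

1. At most $\kappa^2$ features and at most $\kappa^2$ zones, which are added to the sketch. Let $U'$ be the set of objects of $U$ below band $\mu$. We use the islands of $U'$ for the new sketch. We also use *islets*, which are the islands of the light objects of $U'$ when $Y$ is added to $X$. Each islet lies in an island.

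2. At most $\kappa$ *variables*. Each is specified by a *profile* of a heavy object: its zone, which must be one of those just added, and the islands and islets it meets. By (F2) there are $O(m^{12})$ profiles.

3. A graph $E$ on the variables.

A variable is either left unassigned or takes a *value*. A value is an object of $U_B$ in band $\mu$ that has the given profile and clears all other zones of the sketch.

The *scope* of an island or islet $I$ consists of the variables whose profiles contain $I$ and the members of $B$ that meet $I$. Call $I$ *usable* if its scope has at most two elements and is not a pair of variables that are nonadjacent in $E$. Given an assignment, let $B_I$ consist of the values and members of $B$ in the scope of $I$.

An assignment of pairwise disjoint values yields a candidate, which is the union of:

- the values;
- for each usable island $I$, the result of Solve on the objects of $I$, with the new sketch, the band $\mu/\kappa$, and $B_I$;
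- for each usable islet $I$ not inside a usable island, the result of Exit on the objects of $I$ that miss $\bigcup B_I$.

This set is independent, whatever the guess. Its weight and feasibility are given by terms involving at most two variables each. The pairs involved are the edges of $E$ and the pairs of variables that have intersecting values. If these pairs form a graph of treewidth $O(k)$, with the constant of Lemma 4.5, we find the best assignment by dynamic programming in $n^{O(k)}$ time. Otherwise we skip the guess. Solve returns its heaviest candidate.

In the initial call, $U$ is $C$ without the light objects meeting $Y$. The sketch has $X=\bigcup A$ and no zones, and $B=\emptyset$. The band is the lowest one with $\mu\kappa/\sqrt h\ge\lambda g^k$.

### 5.2 Analysis

The recursion in Solve has depth $O(k)$. The arguments of a call, other than $B$, are determined by the sequence of guesses and islands leading to it. The number of such sequences is
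$$2^{O(k\kappa^2\log m)}=2^{O(k^2\sqrt L\log L)}=n^{o(1)}.$$
There are $O(n^2)$ choices of $B$. With memoization, the total running time is therefore $n^{O(k)}$.

**Lemma 5.1.** *If an independent set $S\subseteq C$ is consistent with the node of the subproblem, then $w(\mathrm{sol}(C))\ge(1-2\varepsilon)w(S)$.*

*Proof:* We use induction from the leaves. Let $Y$ be the fence given by consistency, and let $S_h$ be the set of heavy objects of $S$. We first derive from $S$ a target solution $S^*$, and then show that Solve competes with it.

**Stages.** We build a tree of *stages*. A stage has a band $\mu$, a sketch $(X,D)$ with $D\subseteq S_h$, a face $\Phi$ of this sketch, and a set $B_\Phi\subseteq D$ of at most two objects. The members of $S_h$ inside $\Phi$ lie in band $\mu$ or below, and weigh at most $\mu\kappa/\sqrt h$ in total. The root has the band and sketch of the initial call, and $B_\Phi=\emptyset$.

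Let $T$ be the set of members of $S_h$ inside $\Phi$ that lie in band $\mu$, so $|T|\le\kappa$. Apply Lemma 4.4, with $\theta=\mu/h$, to the other members of $S_h$ inside $\Phi$. Add the chosen features to $X$. Add the chosen objects and $T$ to $D$. This gives the *new sketch* of the stage.

A face $\Phi'\subseteq\Phi$ of the new sketch is *good* if it is adjacent to at most two members of $T\cup B_\Phi$. If it is good and contains a member of $S_h$, it becomes a child stage with band $\mu/\kappa$. Those adjacent members form $B_{\Phi'}$, and Lemma 4.4(ii) gives the required weight bound. All other faces inside $\Phi$ are *terminal*.

Removing $Y$ splits the terminal faces into *plots*, which are faces of $(X\cup Y,D)$. A plot is *good* if it is adjacent to at most two members of $D\cup A$ and its room meets none of the features in $X$.

**The losses.** At each stage, Lemma 4.4 loses an $o(1)$ fraction of the heavy weight in $\Phi$. By (F5), at most $2|T|$ faces are not good. They contain heavy weight at most $2|T|\mu/\sqrt h=o(w(T))$. The tree has depth $O(k)$, so the sets $T$ of all stages together weigh $(1-o(1))w(S_h)$.

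A light object of $S$ lies in a good plot, unless it lies in a room met by a feature or in a plot adjacent to three members of $D\cup A$. Every sketch has $O(k\kappa^2)\le L$ features and zones. By (F5), each stage has $O(L)$ such rooms and plots, each of measure at most $\lambda/\sqrt g$.

If $S_h=\emptyset$, there are no such rooms or plots. Otherwise there are $O(k|S_h|)$ stages. In both cases, the light objects outside good plots weigh
$$O(kL|S_h|\lambda/\sqrt g)=o(1)\,w(S_h).$$

**The target.** Let $f$ be a good plot in a room $\Omega$, and let $A_f$ be the set of members of $D\cup A$ adjacent to $f$. Then $f$ is a component of $\Omega\setminus\bigcup A_f$.

Consider a subproblem $C'$ of $(Z_\Omega,A_f)$ that contains an object of $S$ lying in $f$. All objects of $C'$ lie in $f$. They therefore miss $\bigcup A$ and belong to $C$. By induction, $w(\mathrm{sol}(C'))\ge(1-2\varepsilon)w(S\cap C')$.

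Let $S^*$ consist of the sets $T$ of all stages and the objects of all these sets $\mathrm{sol}(C')$. From the latter, omit any object that meets no free cell of the new sketch of its stage. The set $S^*$ is independent.

The omitted objects are pairwise disjoint and lie in cells cut by members of $S_h$. By Lemma 4.1(i), they weigh at most $|S_h|\lambda/\sqrt g=o(1)\,w(S_h)$. Let $w^*$ be the weight function that counts heavy objects with a factor $1-\varepsilon$. For large $n$,
$$w^*(S^*)\ge(1-\varepsilon-o(1))\,w(S_h)+(1-2\varepsilon)\,w(S\setminus S_h)\ge(1-2\varepsilon)\,w(S).$$

It remains to prove the following claim and apply it to the initial call.

**Claim.** *Suppose a call to Solve has the band and sketch of a stage, all objects of $U$ are survivors with home $\Phi$, and $B\subseteq B_\Phi$. Then it returns weight at least $w^*(S^*\cap U)$.*

We use induction from the bottom of the tree of stages. If $\mu\kappa\le\lambda$, the stage has no heavy objects and the argument for Exit below applies directly. Otherwise, guess the features and zones of the stage.

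Consider the islands whose homes are good faces, and the islets whose homes are good plots inside faces that are not good. These sets are pairwise disjoint. By Lemma 4.3(i), each meets at most two members of $T$. Let $E$ consist of the pairs in $T$ that meet a common one of these sets, and draw each pair as an arc inside one such set.

Different arcs come from sets with different homes. By Lemma 4.3(ii), applied with and without $Y$, every cell meets $O(1)$ arcs. Apply Lemma 4.5, using the weights $w$ on $T\cap U$ and zero elsewhere.

Guess the profiles of the remaining members of $T\cap U$, and the restriction of $E$ to them. Every value of a variable is a substitute for the corresponding member of $T$, so this guess passes the treewidth test. Assign the members of $T$ themselves. They contribute at least $(1-\varepsilon)w(T\cap U)$.

Every other object of $S^*\cap U$ survives the new sketch. It misses $X\cup\bigcup D$. If it is heavy, it contains a cell, which is then free. If it is light, it meets a free cell by construction, and it also survives when $Y$ is added. Hence it belongs to an island $I$, and it misses $\bigcup B_I$. There are two cases.

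- The home of $I$ is a child stage $\Phi'$. Then $I$ is usable and $B_I\subseteq B_{\Phi'}$, so the claim applies inductively.

- The home of $I$ is terminal. Then the objects of $S^*$ in $I$ are light. If $I$ is usable, the recursive call has Exit as a candidate. Otherwise its home is not good, so each islet in $I$ containing an object of $S^*$ is usable, since the home of that islet is a good plot.

In the second case, Exit recovers at least the weight of $S^*$ in the set passed to it. Indeed, by Lemma 4.3(i), each component $K$ that it considers has a single plot $f$ as its home. If $K$ contains objects of $S^*$, then $f$ is good and $S^*\cap K\subseteq\mathrm{sol}(Z_\Omega,A_f)$.

Summing these contributions proves the claim, and with it the lemma. ∎

Combining Lemma 5.1 with Corollary 3.2, and rescaling $\varepsilon$, gives the main result.

**Theorem 5.2.** *For every fixed $\varepsilon>0$, there is a deterministic algorithm that, given $n$ weighted pseudo-disks in the plane, computes an independent set of weight at least $(1-\varepsilon)\,\mathrm{opt}$. It runs in $n^{O(1/\varepsilon)}$ time, times a polynomial in the input length.*

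### 5.3 The discrete version

Suppose we are also given a finite set $P$ of points, none on a boundary. We now want a heaviest subfamily that covers each point of $P$ at most once.

**Theorem 5.3.** *The discrete independent set problem for weighted pseudo-disks has a deterministic PTAS, with the running time of Theorem 5.2.*

*Proof:* We use the standard removal of digons (compare the lens bypassing of [RR20]). Objects containing no point of $P$ can always be chosen, so set them aside. Two crossing boundaries enclose three bounded *digons*. While some digon contains no point of $P$, take an inclusion-minimal such digon.

No boundary lies entirely inside it, since every object contains a point. No other boundary enters and leaves through the same side, since that would create a smaller empty digon. So we can pull one side across the digon, just past the other side. This removes two crossings. It changes neither the other pairwise crossing numbers nor the points contained in any object.

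After $O(n^2)$ steps, no empty digon remains. Two objects then intersect exactly when they share a point of $P$, and Theorem 5.2 applies. ∎

### 5.4 Remarks

**Running time.** The exponent $O(1/\varepsilon)$ matches that of the quadtree scheme for disks [Cha03]. A running time of $f(\varepsilon)\,n^{O(1)}$ is impossible even for unweighted unit disks, unless $\mathrm{FPT}=\mathrm{W}[1]$ [Mar05]. The threshold on $n$ assumed in Section 2 is enormous, so the result is of theoretical interest only. Unlike local search, the algorithm needs the arrangement and not just the intersection graph.

**Other objects.** The constant-factor algorithm of [CH12] applies to every family with linear union complexity. We do not obtain a PTAS in that generality, since Section 4 relies on (F1) and (F2). Nor do we treat general axis-parallel rectangles, for which the crossing bound in (F3) fails.
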